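\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=red,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
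\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Eis}{\mathrm{Eis}}

\begin{document}

\title[Limit multiplicities of cusp forms]
{Limit multiplicities and rationality properties of cusp forms on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{11F70, 11F72, 22E55}

\begin{abstract}
Let $G$ be any semisimple group over any global field. We show that the cusp forms on $G$
of large principal congruence level are distributed according to the Plancherel measure,
with an error term that saves a power of the level. The proof uses neither $L$-functions
nor estimates for intertwining operators.

Over function fields we deduce that formal degrees are limits of multiplicities in spaces
of cusp forms, and that cusp forms with a field of rationality of bounded degree have
density zero.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Kazhdan, Solleveld and Varshavsky \cite{KSV} prove that $\Gal(\C/\Q)$ permutes the
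essentially square-integrable representations of a reductive group over a non-archimedean
local field. The mechanism, which goes back to Clozel, is global. A formal degree is a limit
of normalized multiplicities in spaces of functions on a tower of compact arithmetic
quotients, and these spaces are defined over $\Q$. In positive characteristic such towers
are not available, and \cite{KSV} passes to a close $p$-adic field.

Behind this lies an old question, the limit multiplicity problem. Are the cusp forms of
large level distributed according to the Plancherel measure, also when the arithmetic
quotient is not compact? The obstacle is the continuous spectrum. So far it has been bounded
by means of automorphic $L$-functions, and hence only for groups whose $L$-functions are
understood. We answer the question for the principal congruence subgroups of every
semisimple group over every global field.

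\subsection{Notations}
\begin{enumerate}
\item $k$ is a global field and $\A$ is its ring of adeles. For a place $w$, the completion
$k_w$ carries the normalized absolute value $|\cdot|_w$. Non-archimedean places are called
finite. For them $\cO_w$, $\varpi_w$ and $q_w$ are the ring of integers, a uniformizer and
the size of the residue field.

\item $G\neq 1$ is a connected semisimple $k$-group with a closed embedding in $\SL_r$, and
$[G]=G(k)\backslash G(\A)$.

\item $A_0\subset P_0$ are a maximal $k$-split torus and a minimal parabolic $k$-subgroup.
A parabolic $k$-subgroup $P=MU$ is standard if $P\supset P_0$ and $M\supset A_0$.

\item For finite $w$, the group $K_w\subset G(k_w)$ is the stabilizer of a special point in
the apartment of a maximal $k_w$-split torus containing $A_0$. For almost all $w$ we take
$K_w=G(k_w)\cap\SL_r(\cO_w)$. Thus $G(k_w)=P(k_w)K_w$, and $\mu(\cO_w^\times)\subset K_w$
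for all $\mu\in X_*(A_0)$.

\item $\Lambda_w\subset k_w^r$ is a $K_w$-stable lattice, equal to $\cO_w^r$ for almost all
$w$. The kernel of the action of $K_w$ on $\Lambda_w/\varpi_w^n\Lambda_w$ is $K_w(n)$.

\item $S$ is a nonempty finite set of places containing the archimedean ones, and
$G_S=\prod_{w\in S}G(k_w)$.

\item A level is a family $\fn=(n_w)_{w\notin S}$ of nonnegative integers, almost all zero.
We write $w\mid\fn$ if $n_w>0$, and we put
\[
N=\prod\nolimits_{w\notin S}q_w^{n_w},\qquad K(\fn)=\prod\nolimits_{w\notin S}K_w(n_w).
\]

\item We fix Haar measures with $\vol(K_w)=1$ for $w\notin S$. The indicator function of a
set $X$ is $1_X$, and $f^*(g)=\overline{f(g^{-1})}$.

\item $R$ is the right regular representation on $L^2([G])$ and $R_\cusp$ is its restriction
to the cuspidal subspace $L^2_\cusp$. For $\varphi\in L^2([G])$ we write
$\varphi=\varphi^\cusp+\varphi^\Eis$, with $\varphi^\cusp\in L^2_\cusp$ and
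$\varphi^\Eis\perp L^2_\cusp$.

\item $C,c,\theta$ are positive constants which may change from line to line. They depend
only on the choices in (1)--(6). Constants implied by $\ll$ may also depend on the test
function $h$ and on $\eps>0$. So may constants called $C_w$, which equal $1$ for almost all
$w$. None of these depends on $\fn$.
\end{enumerate}

\subsection{Results} \

Our main aim is the following limit formula.

\begin{theorem}\label{thm:A} \textup{(see Theorem \ref{thm:main})} \\
There exists $\delta>0$ such that, for every $h\in C_c^\infty(G_S)$ and all levels $\fn$,
\[
\tr R_\cusp\big(h\otimes 1_{K(\fn)}\big)=\vol([G])\,h(1)+O_h(N^{-\delta}).
\]
\end{theorem}

If $m(\pi)$ is the multiplicity of $\pi=\pi_S\otimes\pi^S$ in $L^2_\cusp$, the left hand side
equals
\[
\vol(K(\fn))\sum\nolimits_\pi m(\pi)\,\dim(\pi^S)^{K(\fn)}\;\tr\pi_S(h).
\]
On the right, $h(1)$ is the integral of $\tr\pi_S(h)$ against the Plancherel measure
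$\mu_{Pl}$ of $G_S$. Over number fields, convergence of these traces is the hypothesis of
Sauvageot's density principle \cite{Sau}, which passes from traces to spectral measures. We
will not use that principle.

For compact quotients the limit multiplicity property goes back to DeGeorge and Wallach
\cite{DW} and Delorme \cite{Del}. For non-compact quotients, multiplicities of discrete
series were studied by Clozel \cite{Clo}, Rohlfs and Speh \cite{RS} and Savin \cite{Sav}.
Shin \cite{Shi} proved equidistribution at finite places for forms with discrete series
components at infinity. For arbitrary test functions, Deitmar and Hoffmann \cite{DH} (in
rank one) and Finis, Lapid and M\"uller \cite{FLM} reduced the problem to bounds for
intertwining operators. Sufficient bounds were established for $\GL_n$ and $\SL_n$ in
\cite{FLM}. Finis and Lapid \cite{FL2,FL3} extended this to the inner forms of these groups,
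to quasi-split classical groups and to $G_2$. These verifications rely on automorphic
$L$-functions and on cases of functoriality. As far as we know, the convergence in Theorem
\ref{thm:A} was open in general, for instance for the split groups of types $F_4$, $E_6$,
$E_7$ and $E_8$ over $\Q$.

Theorem \ref{thm:A} does not contain these earlier results. Where they apply, they include
the residual spectrum, and \cite{FL1b} allows arbitrary congruence subgroups. We do not
prove either extension.

Our starting point is an idea of Lindenstrauss and Venkatesh \cite{LV}. The Hecke
eigenvalues of an Eisenstein series satisfy relations, because the inducing representation
has an automorphic central character. They used this to prove Weyl's law at fixed level, and
Finis and Lapid \cite{FL4} used Hecke operators at many primes to obtain a remainder term.
When the level varies, the relations involve an unknown character $\chi$ modulo $\fn$, and
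there may be about $N$ such characters. The new step is to treat all of them with one test
function. For each $\chi$ we use a positive central element of the group algebra of the
finite group $K(0)/K(\fn)$ which detects $\chi$. The total mass of these elements is only
$O(N^\eps)$, so the sum over $\chi$ costs almost nothing.

Our second aim is to return to the rationality questions. Suppose that $k$ is a function
field. For a cuspidal representation $\pi$, let $\Q(\pi)$ be the fixed field of the
stabilizer of its isomorphism class in $\Gal(\C/\Q)$.

\begin{theorem}\label{thm:B} \textup{(see Theorems \ref{thm:fdeg} and \ref{thm:field})} \\
Let $k$ be a function field.
\begin{enumerate}
\item For $S=\{w\}$ and every irreducible smooth representation $\sigma$ of $G(k_w)$,
\[
\mu_{Pl}(\{\sigma\})=\lim_{N\to\infty}\frac{\vol(K(\fn))}{\vol([G])}\,
\dim\Hom_{G(k_w)}\big(\sigma,(L^2_\cusp)^{K(\fn)}\big).
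\]
\item Let $K'\subset G_S$ be a compact open subgroup which has a factor $K_v$ at a split
place $v\in S$, in the sense of Section \ref{sec:prel}. Fix $B\geq1$. In the space of cusp
forms fixed by $K'K(\fn)$, the proportion taken up by the representations $\pi$ with
$[\Q(\pi):\Q]\leq B$ tends to $0$ as $N\to\infty$.
\end{enumerate}
\end{theorem}

Part (1) is the counterpart in positive characteristic of \cite[Theorem 3.11]{KSV}. Its
right hand side is visibly invariant under $\Gal(\C/\Q)$, which explains the invariance of
square-integrability without a change of field. Statements like (2) were proved by Serre
\cite{Ser} for modular forms, and by Shin and Templier \cite{ST} for cohomological forms on
classical groups.

The paper is arranged as follows. Section \ref{sec:prel} recalls the standard results that
we need. In Section \ref{sec:eis} we show that the non-cuspidal spectrum is negligible at
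points of $[G]$ of small height. In Section \ref{sec:cusp} we show that cusp forms are
negligible at the other points, and we prove Theorem \ref{thm:A}. Section \ref{sec:rat}
contains the proof of Theorem \ref{thm:B}.

\section{Preliminaries about automorphic forms}\label{sec:prel}

The operators $R_\cusp(f)$ with $f\in C_c^\infty(G(\A))$ are of trace class, and only
finitely many levels have $N$ below a given bound. We therefore assume throughout that $N$
is large in terms of $h$.

For a matrix $X$ over $k_w$, let $|X|_w$ be the largest absolute value of its entries. The
height of $g\in G(\A)$ is
\[
\|g\|=\prod\nolimits_w\|g\|_w,\qquad \|g\|_w=\max(1,|g_w|_w,|g_w^{-1}|_w).
\]
It is bounded on compact sets and $\|gg'\|\ll\|g\|\,\|g'\|$. The number of $\gamma\in G(k)$
with $\|\gamma\|\leq Y$ is $\ll Y^C$. By the product formula
\begin{equation}\label{eq:pf}
\prod\nolimits_w|X|_w\geq1\qquad\text{for every nonzero matrix $X$ over $k$.}
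\end{equation}
We also note that $|g-1|_w\leq C_wq_w^{-n}$ for $g\in K_w(n)$.

For $h\in C_c^\infty(G_S)$ and $x\in G(\A)$ we put
\[
\phi=\vol(K(\fn))^{-1/2}\,h\otimes1_{K(\fn)},\qquad
\Theta_{h,x}(y)=\sum\nolimits_{\gamma\in G(k)}\overline{\phi(x^{-1}\gamma y)}.
\]
Then $\phi*\phi^*=(h*h^*)\otimes1_{K(\fn)}$. The function $\Theta_{h,x}$ is smooth, compactly
supported on $[G]$ and fixed by $K(\fn)$. It satisfies
\begin{equation}\label{eq:repr}
\langle\varphi,\Theta_{h,x}\rangle=(R(\phi)\varphi)(x)\qquad\varphi\in L^2([G]).
\end{equation}
Summing over an orthonormal basis of $L^2_\cusp$, we get
\begin{equation}\label{eq:trace}
\tr R_\cusp\big((h*h^*)\otimes1_{K(\fn)}\big)=\int_{[G]}\|\Theta^\cusp_{h,x}\|^2\,dx .
\end{equation}
Let $\Psi$ belong to the Hecke algebra of $K(\fn)$-bi-invariant measures at the places
outside $S$. Then \eqref{eq:repr} gives
\begin{equation}\label{eq:pre}
\langle R(\Psi)\Theta_{h,x},\Theta_{h,x}\rangle=
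\sum\nolimits_{\gamma\in G(k)}(\phi*\Psi*\phi^*)(x^{-1}\gamma x).
\end{equation}
For each finite $w\in S$ we fix an open normal subgroup $K'_w\subset K_w$ under which $h$ is
bi-invariant.

\begin{lemma}\label{lem:id}
If $\|x\|\leq N^{1/3}$, then $\|\Theta_{h,x}\|^2=(h*h^*)(1)$.
\end{lemma}
\begin{proof}
Take for $\Psi$ the unit element in \eqref{eq:pre}. If $\gamma$ contributes and
$g=x^{-1}\gamma x$, then $\gamma-1=x(g-1)x^{-1}$ satisfies
$\prod_w|\gamma-1|_w\ll\|x\|^2N^{-1}$. For large $N$ this is less than $1$, so $\gamma=1$ by
\eqref{eq:pf}.
\end{proof}

\begin{definition}
Let $P=MU$ be a proper standard parabolic subgroup. An irreducible unitary representation of
$G(\A)$ has Eisenstein type $P$ if its underlying admissible representation is a subquotient
of a normalized induced representation $I_P^G(\tau)$. Here $\tau$ must be an irreducible
admissible representation of $M(\A)$ whose central character is trivial on the $k$-points of
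the centre of $M$. We do not require $\tau$ to be unitary.
\end{definition}

We need only the following consequence of the spectral decomposition of Langlands and
Morris. It covers the continuous spectrum, which is induced from discrete automorphic
representations of Levi subgroups. It also covers the residual spectrum, which is spanned by
residues of cuspidal Eisenstein series.

\begin{theorem}\label{thm:spec} \textup{\cite[Chapters V and VI]{MW}} \\
The orthogonal complement of $L^2_\cusp$ in $L^2([G])$ is a direct integral of unitary
representations, each of which is a Hilbert sum of irreducible representations of
Eisenstein type.
\end{theorem}

We fix a place $w_0\in S$ and an element $z\in k_{w_0}^\times$ with $|z|_{w_0}>1$. For
$\lambda\in X_*(A_0)$ we regard $a_\lambda=\lambda(z)$ as an element of $G(\A)$. We also fix
a norm $|\lambda|$ on $X_*(A_0)\otimes\mathbb R$, so that $\|a_\lambda\|\ll e^{C|\lambda|}$.

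\begin{theorem}\label{thm:red} \textup{\cite[\S I.2.1]{MW}} \\
There is a compact set $\cC\subset G(\A)$ such that $G(\A)=\bigcup_\lambda
G(k)a_\lambda\cC$, where $\lambda$ runs over the dominant elements of $X_*(A_0)$.
\end{theorem}

This is the usual covering by a Siegel set. To bring it into this form one uses that
$\A^\times/k^\times z^\Z$ is compact, and that conjugation by the $a_\lambda^{-1}$ keeps a
compact subset of $P_0(\A)$ bounded.

Choose a maximal $k$-torus $T\supset A_0$, with splitting field $k'$, Weyl group $W$ and
complex dual torus $\hat T$. Cocharacters of $T$ are characters of $\hat T$. We call a finite
place $v$ \emph{split} if it splits completely in $k'$, if $K_v=G(k_v)\cap\SL_r(\cO_v)$ is
hyperspecial, and if $T$ extends to a torus in the corresponding model of $G$. The last two
conditions exclude only finitely many places. For each split $v$ we fix an embedding
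$k'\to k_v$ over $k$.

\begin{theorem}\label{thm:sat} \textup{(Satake, Macdonald \cite{Mac})} \\
For split $v$, the Satake transform $y\mapsto\hat y$ identifies the spherical Hecke algebra
of $(G(k_v),K_v)$ with $\C[\hat T]^W$. The involution $*$ becomes complex conjugation of
functions on the maximal compact subgroup $\hat T_c$.
\begin{enumerate}
\item If $\hat y$ lies in a fixed finite dimensional subspace, then $y$ is supported on the
elements with $\|g\|_v\leq q_v^C$.
\item We have $y(1)=\int_{\hat T_c}\hat y\,d\nu_v$ for a probability measure $\nu_v$. Its
density lies between two positive multiples, independent of $v$, of
$\prod_{\beta>0}|1-\beta^\vee(t)|^2$, the product over the positive roots of $(G,T)$.
\end{enumerate}
\end{theorem}

\section{Representations of Eisenstein type}\label{sec:eis}

In this section we bound $\Theta^\Eis_{h,x}$ when $x$ has small height. Until Theorem
\ref{thm:eis} we fix a proper standard parabolic subgroup $P=MU$, and a nontrivial
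$\mu\in X_*(A_0)$ whose image is central in $M$. The solvable group $H=\mu(\Gm)U$ is normal
in $P$.

\subsection{Some results about finite groups} \

Consider the finite group
\[
\bar K=K(0)/K(\fn)=\prod\nolimits_{w\mid\fn}K_w/K_w(n_w).
\]
Let $\bar P$ and $\bar U$ be the images in $\bar K$ of the products of the groups
$P(k_w)\cap K_w$ and $U(k_w)\cap K_w$. Let $\bar H$ be generated by $\bar U$ and the images
of the groups $\mu(\cO_w^\times)$. Then $\bar U$ is normal in $\bar P$, and $\bar H/\bar U$ is
central in $\bar P/\bar U$.

For a character $\chi$ of $\bar H/\bar U$, let $e_\chi\in\C[\bar H]$ be the corresponding
idempotent. It commutes with $\bar P$, so we can define
\[
\Phi_\chi=\sum\nolimits_{s\in\bar K/\bar P}s\,e_\chi\,s^{-1}\in\C[\bar K],\qquad
\Phi^b=\sum\nolimits_\chi\chi(b)\Phi_\chi\quad(b\in\bar H).
\]
We view elements of $\C[\bar K]$ also as functions on $\bar K$, by taking coefficients. For
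$g\in\bar K$, let $p(g)$ be the proportion of $s\in\bar K$ with $s^{-1}gs\in\bar H$.

\begin{lemma}\label{lem:Phi}
\begin{enumerate}
\item On an irreducible representation $\rho$ of $\bar K$, the element $\Phi_\chi$ acts by a
nonnegative scalar. This scalar is at least $1$ if $e_\chi\rho\neq0$.
\item For all $b\in\bar H$ and $g\in\bar K$ we have $0\leq\Phi^b(g)\ll N^\eps p(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $\Phi_\chi$ is central, and taking traces shows that it acts by
$[\bar K:\bar P]\dim(e_\chi\rho)/\dim\rho$. If the $\bar P$-stable subspace $e_\chi\rho$ is
nonzero, then its $[\bar K:\bar P]$ translates span $\rho$.

(2) The sum $\sum_\chi\chi(b)e_\chi$ is the uniform probability measure on $b\bar U$. Hence
\[
\Phi^b(g)=|\bar U|^{-1}\,\#\{s\in\bar K/\bar P: s^{-1}gs\in b\bar U\}
\leq\frac{|\bar K|}{|\bar P|\,|\bar U|}\,p(g).
\]
Let $X$ be one of $G,P,U$. For $n\geq1$, the image of $X(k_w)\cap K_w$ in $K_w/K_w(n)$ has
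order $q_w^{n\dim X}$, up to a factor bounded above and below independently of $w$ and $n$.
For almost all $w$ this holds because $X$ has a smooth model with connected fibres. For each
remaining $w$ it is the volume of a small ball in the manifold $X(k_w)$. As
$\dim G=\dim P+\dim U$, the above fraction is at most $C^{\#\{w\mid\fn\}}$. This is
$\ll N^\eps$, since $q_w^\eps\geq C$ for almost all $w$.
\end{proof}

Next we show that $p(g)$ is small when $g$ comes from a non-central rational element. Much
more general estimates of this kind were proved over number fields in \cite{FL1a}. The case
at hand has a short proof in any characteristic.

\begin{lemma}\label{lem:poly}
Let $w$ be finite and let $f$ be a nonzero polynomial over $k_w$, in $d$ variables and of
degree at most $D$. Let $|f|$ be the largest absolute value of its coefficients. For
$\epsilon>0$, the proportion of $y\in\cO_w^d$ with $|f(y)|_w\leq\epsilon|f|$ is at most
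$C\epsilon^\theta$, where $C$ and $\theta$ depend only on $d$ and $D$.
\end{lemma}
\begin{proof}
We may assume that $|f|=1$ and $\epsilon<1$. For $d=1$ and $y\in\cO_w$ we have
$|f(y)|_w=\prod|y-y_j|_w$, the product over the roots $y_j$ of $f$ with $|y_j|_w\leq1$. So
the set in question is covered by $D$ discs of radius $\epsilon^{1/D}$, and it has measure at
most $D\epsilon^{1/D}$.

For $d>1$ write $f=\sum_jf_j(y')y_d^j$ and choose $j$ with $|f_j|=1$. By induction we can
bound the proportion of $y'$ with $|f_j(y')|_w\leq\epsilon^{1/2}$. For every other $y'$ we
apply the case $d=1$ with $\epsilon^{1/2}$ in place of $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:fix}
Let $\gamma\in G(k)$ be non-central and let $x\in G(\A)$. Suppose that $g=x^{-1}\gamma x$
satisfies $g_w\in K_w$ for all $w\mid\fn$. Then its image in $\bar K$ satisfies
\[
p(g)\ll N^{-\theta}(\|x\|\,\|g\|)^C .
\]
\end{proposition}
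\begin{proof}
Choose a $k$-basis of the Lie algebra of $G$, and put $d_w(g)=|\Ad(g_w)-1|_w$. Let
$f_1,f_2,\ldots$ be finitely many generators of the ideal of $H$ in $k[G]$. The unipotent
radical $U^-$ of the parabolic subgroup opposite to $P$ is isomorphic over $k$ to an affine
space. We use coordinates $y$ on it which vanish at the identity, and expand
\[
f_i(y^{-1}gy)=\sum\nolimits_Ic_{i,I}(g)\,y^I\qquad c_{i,I}\in k[G].
\]
A geometric point $g$ at which all $c_{i,I}$ vanish lies in $yHy^{-1}$ for all $y\in U^-$.
Since $P$ normalizes $H$ and $U^-P$ is dense, $g$ lies in all conjugates of $H$. Their
intersection is a solvable normal subgroup, so it is central. By the Nullstellensatz, some
power of each entry of $\Ad(g)-1$ lies in the ideal generated by the $c_{i,I}$. Hence there
is an integer $e\geq1$ such that, for all finite $w$,
\begin{equation}\label{eq:null}
d_w(g')^e\leq C_w\max\nolimits_{i,I}|c_{i,I}(g')|_w\qquad g'\in K_w .
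\end{equation}

We have $p(g)=\prod_{w\mid\fn}p_w$, where $p_w$ is the analogous proportion in
$K_w/K_w(n_w)$. Let $B_w\subset U^-(k_w)\cap K_w$ be a coordinate box around the identity,
equal to the unit box for almost all $w$. We may compute $p_w$ by conjugating with $sy$,
where $s\in K_w$ and $y\in B_w$ are independent and uniformly distributed. Fix $s$ and put
$g'=s^{-1}g_ws$, so that $d_w(g)\leq C_wd_w(g')$. If the image of $y^{-1}g'y$ lies in
$\bar H$, then $|f_i(y^{-1}g'y)|_w\leq C_wq_w^{-n_w}$ for all $i$. By \eqref{eq:null} and
Lemma \ref{lem:poly},
\[
p_w\leq C\,C_w\big(q_w^{-n_w}d_w(g)^{-e}\big)^\theta .
\]

It remains to bound $\prod_{w\mid\fn}d_w(g)$ from below. For every place $w$ we have
$d_w(\gamma)\leq C_w\|x\|_w^Cd_w(g)$ and $d_w(g)\leq C_w\|g\|_w^C$. As $\Ad(\gamma)\neq1$,
the inequality \eqref{eq:pf} gives
\[
1\leq\prod\nolimits_wd_w(\gamma)\ll(\|x\|\,\|g\|)^C\prod\nolimits_{w\mid\fn}d_w(g).
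\]
We multiply the bounds for the $p_w$, and absorb $C^{\#\{w\mid\fn\}}\ll N^\eps$ by decreasing
$\theta$.
\end{proof}

\subsection{Hecke operators at two places} \

The next lemma provides Hecke operators which have mean zero for the Plancherel measure,
but which are positive wherever a certain relation nearly holds. Part (3) allows non-tempered
representations.

\begin{lemma}\label{lem:hecke}
There are constants $c_0,\kappa>0$ and an integer $d$ with the following property. For any
two distinct split places $v,v'$ there are spherical Hecke functions $y_j$ $(|j|\leq d)$ on
$G(k_v)\times G(k_{v'})$ such that:
\begin{enumerate}
\item $y_j(1)=0$, $\|y_j\|_2\leq C$, and $y_j$ is supported on the elements with
$\|g\|\leq(q_vq_{v'})^C$.
\item For $\zeta\in\C$ with $|\zeta|=1$, the element $Y_\zeta=\sum_j\zeta^jy_j$ is
self-adjoint.
\item Consider an irreducible unitary spherical representation whose Satake parameters have
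representatives $t,t'\in\hat T$ with
\[
|1-\zeta\,\mu(t)\mu(t')^{-1}|\leq\kappa .
\]
Then $Y_\zeta$ acts on its spherical vector by a scalar $\geq c_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=|W\mu|$, and let $s_1,\ldots,s_m\in\C[\hat T]^W$ be the elementary symmetric functions
of the characters in $W\mu$. Since $G$ is semisimple, the sum of the orbit $W\mu$ is zero,
so $s_m=1$. We define $W\times W$-invariant functions on $\hat T\times\hat T$ by
\[
Q_\zeta(t,t')=\prod_{\xi,\xi'\in W\mu}\big(1-\zeta\,\xi(t)\xi'(t')^{-1}\big),\qquad
D(t,t')=\big(b(t)\,b(t')\big)^{m^3},
\]
where $b=\sum_js_js_j^*$. Let $\mathbb E$ denote integration against $\nu_v\times\nu_{v'}$.
The function $Q_\zeta$ is nonzero and depends continuously on $\zeta$. By Theorem
\ref{thm:sat}.(2) there are $c_0,C_0>0$, independent of $v$ and $v'$, such that
\[
\mathbb E(Q_\zeta Q_\zeta^*)\geq2c_0\quad\text{for }|\zeta|=1,\qquad\mathbb E(D)\leq C_0 .
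\]
We put
\[
Z_\zeta=Q_\zeta Q_\zeta^*-(c_0/C_0)D,\qquad\hat Y_\zeta=\mathbb E(Z_\zeta)-Z_\zeta .
\]
Then $\mathbb E(Z_\zeta)\geq c_0$ and $\mathbb E(\hat Y_\zeta)=0$. On the unit circle,
$\hat Y_\zeta$ is a self-adjoint Laurent polynomial in $\zeta$ of degree at most $d=m^2$. Its
coefficients $\hat y_j$ lie in a bounded subset of a fixed finite dimensional space. So (1)
and (2) follow from Theorem \ref{thm:sat}.

At the parameter of a unitary representation, $f^*$ takes the complex conjugate of the value
of $f$. Thus $b(t)=\sum_j|s_j(t)|^2\geq1$, and likewise for $t'$. The usual bound for the
roots of a monic polynomial gives $|\xi(t)|\leq2b(t)^{1/2}$. From $s_m=1$ we get
$|\xi'(t')|^{-1}\leq(2b(t')^{1/2})^{m-1}$. Hence each of the $m^2$ factors of $Q_\zeta(t,t')$
has absolute value at most $2^{m+1}(b(t)b(t'))^{m/2}$. In the situation of (3) one factor is
at most $\kappa$, so
\[
|Q_\zeta(t,t')|^2\leq\kappa^2\,4^{(m+1)m^2}D(t,t').
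\]
For small enough $\kappa$ this gives $Z_\zeta(t,t')\leq0$, and then
$\hat Y_\zeta(t,t')\geq c_0$.
\end{proof}

Let $n_k=[k:\Q]$ if $k$ is a number field, and $n_k=0$ otherwise. For a small constant $a>0$,
to be chosen later, we put
\[
L=N^a,\qquad J=\lceil L^{1/2}\rceil,\qquad\eta=L^{-1/(2n_k+2)} .
\]

\begin{lemma}\label{lem:pairs}
There are $2J$ distinct split places $v_i,v'_i$ $(1\leq i\leq J)$, outside $S$, not dividing
$\fn$ and with $q_{v_i},q_{v'_i}\leq L$, and there are elements $\alpha_i\in k^\times$, such
that:
\begin{enumerate}
\item $\alpha_i$ has valuation $1$ at $v_i$, $-1$ at $v'_i$ and $0$ at all other finite
places.
\item $\mu(\alpha_i)\in K'_w$ for all finite $w\in S$.
\item $\alpha_i$ lies within distance $\eta$ of $1$ at all archimedean places.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mathcal U=\prod_w\mathcal U_w$, the product over the finite places. Here
$\mathcal U_w=\cO_w^\times$ for $w\notin S$, and $\mathcal U_w=\cO_w^\times\cap\mu^{-1}(K'_w)$
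for $w\in S$. Let $\mathcal B$ be the set of ideles which are $1$ at the finite places and
within $\eta/3$ of $1$ at the archimedean places. The classes of norm one in
$k^\times\backslash\A^\times/\mathcal U$ form a compact group. Therefore the classes with
norm in $[L^{-1},1]$ are covered by $\ll\eta^{-n_k}\log L\leq L^{1/2}\log L$ translates of
$\mathcal B$.

By Chebotarev's theorem there are $\gg L/\log L$ split places with $q_v\leq L$. Only
$O(\log N)$ of them lie in $S$ or divide $\fn$. Assign each of the others to a translate that
contains the class of $\varpi_v$, and pair off the places within each translate. For large
$N$ this gives at least $J$ disjoint pairs. For such a pair
$\varpi_v\varpi_{v'}^{-1}\in\alpha\,\mathcal B\mathcal B^{-1}\mathcal U$ with
$\alpha\in k^\times$, and $\alpha$ has the three properties.
\end{proof}

\subsection{Amplification} \

Let $b_i\in\bar H$ be the image of $(\mu(\alpha_i))_{w\mid\fn}$. Let
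$Y_{i,\zeta}=\sum_j\zeta^jy_{i,j}$ be the element of Lemma \ref{lem:hecke} for the pair
$v_i,v'_i$. We define an element of the Hecke algebra of level $K(\fn)$ by
\begin{equation}\label{eq:amp}
\cY_P=\sum\nolimits_\chi\Phi_\chi\otimes\Big(\sum\nolimits_{i=1}^JY_{i,\chi(b_i)}\Big)^2 .
\end{equation}
The two tensor factors live at disjoint sets of places. Hence every term of \eqref{eq:amp}
acts as a positive semidefinite operator on the $K(\fn)$-fixed vectors of any unitary
representation.

If $k$ is a number field, let $z_1,\ldots,z_l$ be generators of the centre of the complexified
enveloping algebra of $\prod_{w\mid\infty}G(k_w)$ whose Harish-Chandra images are
homogeneous. For a function field we take $l=0$. In both cases we put $z_0=1$.

\begin{proposition}\label{prop:lower}
Let $\pi$ have Eisenstein type $P$. For every smooth vector $u$ of $\pi$ which is fixed by
$K(\fn)$ and by the groups $K'_w$,
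\[
\|u\|^2\leq CJ^{-2}\langle\pi(\cY_P)u,u\rangle+C\eta^2\sum\nolimits_{i=0}^l\|\pi(z_i)u\|^2 .
\]
\end{proposition}
\begin{proof}
We may assume that $u\neq0$. The $z_i$ act on $\pi$ by scalars, and we put
$|\pi|^2=\sum_i|\pi(z_i)|^2$. Let $c_1>0$ be a small constant. If $|\pi|\geq c_1/\eta$, then
the second term suffices. So we assume that $|\pi|<c_1/\eta$.

Let $\pi$ be a subquotient of $I_P^G(\tau)$. Composing the central character of $\tau$ with
$\mu$ gives a character $\omega=\prod_w\omega_w$ of $k^\times\backslash\A^\times$, not
necessarily unitary. We evaluate the identity $\omega(\alpha_i)=1$ place by place.

Let $w$ be finite. By the Iwasawa decomposition, the restriction of $I_P^G(\tau_w)$ to $K_w$
is induced from $P(k_w)\cap K_w$. By Frobenius reciprocity, every $K_w$-type of $\pi_w$ has
a nonzero quotient on which $U(k_w)\cap K_w$ acts trivially and on which $\mu(s)$ acts by
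$\omega_w(s)$, for $s\in\cO_w^\times$. This has three consequences.
\begin{itemize}
\item For $w\notin S$ with $w\nmid\fn$, the character $\omega_w$ is unramified.
\item For finite $w\in S$ we have $\omega_w(\alpha_i)=1$, by Lemma \ref{lem:pairs}.(2).
\item The $\omega_w$ with $w\mid\fn$ define a character $\chi$ of $\bar H/\bar U$, with
$\chi(b_i)=\prod_{w\mid\fn}\omega_w(\alpha_i)$. Every irreducible $\bar K$-subrepresentation
$\rho$ of $\pi^{K(\fn)}$ satisfies $e_\chi\rho\neq0$.
\end{itemize}

Let $v$ be $v_i$ or $v'_i$. Since $\pi_v$ is spherical, $\tau_v$ is a subquotient of the
principal series of $M(k_v)$ attached to an unramified character $t_v\in\hat T$ of $T(k_v)$.
Then $t_v$ represents the Satake parameter of $\pi_v$. Comparing central characters gives
$\mu(t_v)=\omega_v(\varpi_v)$.

Finally let $\omega_\infty$ be the archimedean part of $\omega$, which is trivial for a
function field. Its differential is the composition of $d\mu$ with a representative of the
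infinitesimal character of $\pi$. Linear forms satisfy homogeneous equations of integral
dependence over the Weyl group invariants, so this representative has norm at most $C|\pi|$.
By Lemma \ref{lem:pairs}.(3) we can choose $c_1$ so small that
$|1-\omega_\infty(\alpha_i)^{-1}|\leq\kappa$.

The identity $\omega(\alpha_i)=1$ now reads
\[
\chi(b_i)\,\mu(t_{v_i})\,\mu(t_{v'_i})^{-1}=\omega_\infty(\alpha_i)^{-1}.
\]
By Lemma \ref{lem:hecke}.(3), each $Y_{i,\chi(b_i)}$ acts on $u$ by a scalar $\geq c_0$. By
Lemma \ref{lem:Phi}.(1) we have $\Phi_\chi\geq1$ on $\pi^{K(\fn)}$. Keeping only the term of
\eqref{eq:amp} indexed by this $\chi$, we get
$\langle\pi(\cY_P)u,u\rangle\geq(c_0J)^2\|u\|^2$.
\end{proof}

\begin{proposition}\label{prop:upper}
For all $x\in G(\A)$,
\[
\langle R(\cY_P)\Theta_{h,x},\Theta_{h,x}\rangle\ll
N^\eps\big(J+J^2N^{-\theta}(\|x\|L)^C\big),
\]
where $\theta$ and $C$ do not depend on $a$.
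\end{proposition}
\begin{proof}
We expand the square in \eqref{eq:amp} and sum over $\chi$. This writes
$\phi*\cY_P*\phi^*$ as the sum, over $1\leq i,i'\leq J$ and $|j|,|j'|\leq d$, of the functions
\begin{equation}\label{eq:term}
(h*h^*)\otimes\Phi^b\otimes(y_{i,j}*y_{i',j'}),\qquad b=b_i^jb_{i'}^{j'} .
\end{equation}
Here $\Phi^b$ is a function on $\prod_{w\mid\fn}K_w$, and we use $1_{K_w}$ at all remaining
places. By Lemma \ref{lem:hecke}.(1) and the Cauchy--Schwarz inequality,
$y_{i,j}*y_{i',j'}$ is bounded by a constant. The function \eqref{eq:term} is supported on
elements with $\|g\|\ll L^C$. We insert it in \eqref{eq:pre}.

There are finitely many central $\gamma$, and they lie in $K_v$ for all split $v$. If
$i\neq i'$, the last factor of \eqref{eq:term} takes the value $y_{i,j}(1)y_{i',j'}(1)=0$ at
such $\gamma$. There are $O(J)$ terms with $i=i'$, and each contributes $\ll N^\eps$ by Lemma
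\ref{lem:Phi}.(2).

A non-central $\gamma$ can contribute only if $\|\gamma\|\ll(\|x\|L)^C$, and there are
$\ll(\|x\|L)^C$ such elements. By Lemma \ref{lem:Phi}.(2) and Proposition \ref{prop:fix},
each contributes $\ll N^{\eps-\theta}(\|x\|L)^C$ to each of the $O(J^2)$ terms.
\end{proof}

\begin{theorem}\label{thm:eis}
There exists $\delta_1>0$, independent of $h$, such that
\[
\|\Theta^\cusp_{h,x}\|^2=(h*h^*)(1)+O(N^{-\delta_1})\qquad
\text{uniformly for }\|x\|\leq N^{\delta_1}.
\]
\end{theorem}
\begin{proof}
Write $\Theta=\Theta_{h,x}$. We decompose $\Theta^\Eis$ according to Theorem \ref{thm:spec},
apply Proposition \ref{prop:lower} to its components and integrate. The operators $R(\cY_P)$
are positive semidefinite. They commute with the projection on $L^2_\cusp$, as do the
$R(z_i)$. Hence
\[
\|\Theta^\Eis\|^2\ll J^{-2}\sum\nolimits_P\langle R(\cY_P)\Theta,\Theta\rangle+
\eta^2\sum\nolimits_i\|R(z_i)\Theta\|^2 ,
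\]
where $P$ runs over the proper standard parabolic subgroups.

Suppose that $a\leq1/3$ and $\|x\|\leq N^a$. We have $R(z_i)\Theta=\Theta_{h_i,x}$ for a
derivative $h_i$ of $h$, so $\|R(z_i)\Theta\|\ll1$ by Lemma \ref{lem:id}. Proposition
\ref{prop:upper} now gives
\[
\|\Theta^\Eis\|^2\ll N^{\eps-a/2}+N^{\eps+2Ca-\theta}+N^{-a/(n_k+1)} .
\]
We choose $a$ with $2Ca\leq\theta/2$, and then $\eps$ and $\delta_1\leq a$ small enough. The
right hand side becomes $\ll N^{-\delta_1}$, and Lemma \ref{lem:id} finishes the proof.
\end{proof}

\section{Cusp forms}\label{sec:cusp}

In this section we bound the part of the integral \eqref{eq:trace} that Theorem \ref{thm:eis}
does not cover.

\subsection{Estimates on Siegel sets} \

For dominant $\lambda\in X_*(A_0)$, let $X_\lambda$ be the image of $a_\lambda\cC$ in $[G]$.
For a compact set $\Omega\subset G(\A)$ we put
\[
\Gamma_\lambda(\Omega)=\{\gamma\in G(k):a_\lambda^{-1}\gamma a_\lambda\in\Omega\}.
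\]
Fix a compact neighbourhood $E$ of $1$ in $G_S$. Let $\Omega_S$ be a compact neighbourhood of
$1$ which contains $E\,\mathrm{supp}(h)\,\mathrm{supp}(h)^{-1}E^{-1}$, and put
\[
\Sigma_\lambda=\Gamma_\lambda\big(\cC\,\Omega_SK(\fn)\,\cC^{-1}\big).
\]
For $h'\in C_c^\infty(G_S)$ supported in $E\,\mathrm{supp}(h)$, the formula \eqref{eq:pre}
shows that
\begin{equation}\label{eq:count}
\|\Theta_{h',x}\|^2\ll\sup|h'|^2\cdot|\Sigma_\lambda|\qquad x\in a_\lambda\cC .
\end{equation}

\begin{lemma}\label{lem:pack}
We have $\vol(X_\lambda)\ll e^{-c|\lambda|}$ and
$\vol(X_\lambda)\,|\Sigma_\lambda|\ll e^{-c|\lambda|}+N^{-c}$.
\end{lemma}
\begin{proof}
If $x\in a_\lambda\cC$ and $\gamma\in\Gamma_\lambda(\Omega)$, then
$\gamma x\in a_\lambda\Omega\cC$. By unfolding,
\begin{equation}\label{eq:pack}
\vol(X_\lambda)\,|\Gamma_\lambda(\Omega)|\leq\vol(\Omega\cC).
\end{equation}
This settles the case $\lambda=0$. For $\lambda\neq0$, choose a root $\beta$ of $A_0$ with
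$\langle\beta,\lambda\rangle$ maximal. Then $|\beta(a_\lambda)|_{w_0}\geq e^{c|\lambda|}$, and
$2\beta$ is not a root. So the root group of $\beta$ is a vector group, and there is an
embedding $u:\mathbb G_a\to G$ over $k$ with $a\,u(t)a^{-1}=u(\beta(a)t)$ for $a\in A_0$. For
$1\leq Y\leq|\beta(a_\lambda)|_{w_0}$ put
\[
\mathcal T_Y=\{t\in k:|t|_{w_0}\leq Y\text{ and }|t|_w\leq1\text{ for }w\neq w_0\}.
\]
By Minkowski's theorem, or by Riemann--Roch, $|\mathcal T_Y|\gg Y$. The set $u(\mathcal T_Y)$
is contained in $\Gamma_\lambda(\Omega_1)$, for a compact set $\Omega_1$ independent of
$\lambda$ and $Y$. Taking $Y$ maximal in \eqref{eq:pack} gives the first estimate.

The set $u(\mathcal T_Y)\Sigma_\lambda$ is contained in $\Gamma_\lambda(\Omega_2)$, for a
compact set $\Omega_2$ independent of $\lambda$, $Y$ and $\fn$. Suppose that
$u(t)\gamma=u(t')\gamma'$ with $t\neq t'$ in $\mathcal T_Y$ and
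$\gamma,\gamma'\in\Sigma_\lambda$. Then $u(t-t')=\gamma'\gamma^{-1}$. Since $a_\lambda$ is
trivial outside $S$, we have $|\gamma'\gamma^{-1}-1|_w\leq C_wq_w^{-n_w}$ for $w\notin S$. On
the other hand $\prod_{w\in S}|u(t-t')-1|_w\ll Y^C$. By \eqref{eq:pf} this forces
$N\ll Y^C$.

So for $Y\leq N^c$, with $c$ small and $N$ large, the products $u(t)\gamma$ are distinct.
Then \eqref{eq:pack} gives $\vol(X_\lambda)\,Y\,|\Sigma_\lambda|\ll1$. We take
$Y=\min(|\beta(a_\lambda)|_{w_0},N^c)$.
\end{proof}

The term $N^{-c}$ is not summable over $\lambda$. For large $\lambda$ we use cuspidality, in
a form that is uniform in the level.

\begin{lemma}\label{lem:decay}
There is a constant $C_1$, independent of $h$, such that
\[
\|\Theta^\cusp_{h,x}\|^2\ll e^{-c|\lambda|}\,|\Sigma_\lambda|\qquad
\text{for }|\lambda|\geq C_1\log N,\ x\in a_\lambda\cC .
\]
If $k$ is a function field, then $\Theta^\cusp_{h,x}=0$ for these $x$.
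\end{lemma}
\begin{proof}
Choose a simple root $\alpha$ of $A_0$ with $\langle\alpha,\lambda\rangle$ maximal, and let
$U$ be the unipotent radical of the corresponding maximal standard parabolic subgroup. For
each $\alpha$ we fix $\mu\in X_*(A_0)$ which is positive on $\alpha$ and zero on the other
simple roots. Let $n$ be the largest integer for which $\lambda-2n\mu$ is dominant. Then
$n\geq c|\lambda|-1$.

For $u\in U$, decompose the matrix $u-1=\sum_\xi u_\xi$ into $A_0$-weight vectors. Every
weight $\xi$ that occurs is a nonempty sum of roots in $U$. Therefore
\begin{equation}\label{eq:wts}
\langle\xi,\mu\rangle\geq1\qquad\text{and}\qquad\langle\xi,\lambda-2n\mu\rangle\geq0 .
\end{equation}
There is a compact set $\mathcal D\subset U(\A)$ such that
\begin{equation}\label{eq:cover}
U(\A)=U(k)\,\mu(s)\mathcal D\mu(s)^{-1}\qquad
\text{for all ideles $s$ with }1\leq|s|\leq|z|_{w_0}.
\end{equation}
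Indeed, $U(k)\backslash U(\A)$ is compact, $\mu(k^\times)$ normalizes $U(k)$, and these
ideles form a compact set modulo $k^\times$.

We choose $s$ as follows. Let $\varrho=e^{-c_2|\lambda|}$ for a small constant $c_2>0$. At the
archimedean places $w\neq w_0$ we put $s_w=\varrho$. At the finite places $w\neq w_0$ we put
$s_w=\varpi_w^{n_w+m_w}$. Here $n_w=0$ for $w\in S$, and the $m_w$ are fixed nonnegative
integers, almost all zero, to be specified below. Finally $s_{w_0}=z^j$, where $j$ is such
that $1\leq|s|<|z|_{w_0}$. Then $j\leq C(\log N+c_2|\lambda|)+O(1)$. If $c_2$ is small and
$C_1$ is large, we get $j\leq n$.

Let $u\in\mu(s)\mathcal D\mu(s)^{-1}$ and put $g=x^{-1}ux$. For $w\neq w_0$, the first
inequality of \eqref{eq:wts} gives $|g_w-1|_w\leq C_w|s_w|_w$, with $C_w$ independent of the
$m_w$. So we can choose the $m_w$ such that $g_w\in K_w(n_w)$ for $w\notin S$, and
$g_w\in K'_w$ for finite $w\in S\setminus\{w_0\}$. At $w_0$, conjugation by
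$a_\lambda^{-1}\mu(z^j)$ multiplies the weight $\xi$ by $z$ to the power
\[
-\langle\xi,\lambda-2n\mu\rangle+(j-2n)\langle\xi,\mu\rangle\leq-n .
\]
Hence $|g_{w_0}-1|_{w_0}\ll|z|_{w_0}^{-n}$. If $w_0$ is finite, this gives
$g_{w_0}\in K'_{w_0}$ for large $N$.

Thus $\phi$ is left invariant under the finite part of $g$, and the archimedean part
$g_\infty$ is within $O(e^{-c|\lambda|})$ of $1$. It follows that
\[
\Theta_{h,ux}-\Theta_{h,x}=\Theta_{h',x}\qquad\text{with}\qquad h'=h(g_\infty^{-1}\,\cdot\,)-h .
\]
We have $\sup|h'|\ll e^{-c|\lambda|}$, and $h'=0$ for a function field.

Now let $\varphi\in L^2_\cusp$. The continuous function $\psi=R(\phi)\varphi$ satisfies
$\int_{U(k)\backslash U(\A)}\psi(ux)\,du=0$. By \eqref{eq:cover} and \eqref{eq:repr},
\[
|\langle\varphi,\Theta_{h,x}\rangle|=|\psi(x)|\leq\sup\nolimits_u|\psi(ux)-\psi(x)|
\leq\|\varphi\|\,\sup\nolimits_u\|\Theta_{h',x}\| ,
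\]
where $u$ runs over $\mu(s)\mathcal D\mu(s)^{-1}$. We take $\varphi=\Theta^\cusp_{h,x}$ and
apply \eqref{eq:count}.
\end{proof}

\subsection{Limit multiplicities} \

We can now prove Theorem \ref{thm:A}.

\begin{theorem}\label{thm:main}
There exists $\delta>0$ such that, for every $h\in C_c^\infty(G_S)$,
\[
\tr R_\cusp\big(h\otimes1_{K(\fn)}\big)=\vol([G])\,h(1)+O_h(N^{-\delta}).
\]
\end{theorem}
\begin{proof}
By the Dixmier--Malliavin theorem \cite{DM}, every test function is a finite sum of
convolutions of two test functions. By polarization it is a linear combination of functions
$h*h^*$. So it suffices to evaluate the integral \eqref{eq:trace}.

Choose $\delta_2>0$, independent of $h$, such that $\|x\|\leq N^{\delta_1}$ whenever
$x\in a_\lambda\cC$ and $|\lambda|\leq\delta_2\log N$. Let $X$ be the union of the
corresponding sets $X_\lambda$. By Theorem \ref{thm:red}, the other $X_\lambda$ cover
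$[G]\setminus X$. By Lemma \ref{lem:pack} this complement has volume $\ll N^{-c}$. Hence
Theorem \ref{thm:eis} gives
\[
\int_X\|\Theta^\cusp_{h,x}\|^2\,dx=\vol([G])\,(h*h^*)(1)+O(N^{-c}).
\]
On the other $X_\lambda$ we use \eqref{eq:count} if $|\lambda|<C_1\log N$, and Lemma
\ref{lem:decay} otherwise. With Lemma \ref{lem:pack} we find
\[
\int_{[G]\setminus X}\|\Theta^\cusp_{h,x}\|^2\,dx\ll
\sum_{\delta_2\log N<|\lambda|<C_1\log N}\big(e^{-c|\lambda|}+N^{-c}\big)
+\sum_{|\lambda|\geq C_1\log N}e^{-c|\lambda|}.
\]
The first sum has $O((\log N)^{\dim A_0})$ terms. So both sums are bounded by a negative
power of $N$, with an exponent independent of $h$.
\end{proof}

\section{Rationality over function fields}\label{sec:rat}

In this section $k$ is a function field.

\subsection{Spectral measures of Hecke operators} \

Fix a compact open subgroup $K'\subset G_S$. Let $\mathcal H$ be its Hecke algebra, with the
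basis of double coset operators, and let $\cA_\fn$ be the space of vectors in $L^2_\cusp$
fixed by $K'K(\fn)$.

By Lemma \ref{lem:decay}, applied to $h=1_{K'}$, the functions in $\cA_\fn$ are supported on
one finite subset of $[G]/K'K(\fn)$. For such functions cuspidality is a system of linear
equations with rational coefficients. Hence the $\Z$-valued functions form a lattice
$\cA_\fn(\Z)$ which spans $\cA_\fn$. This lattice is stable under the double coset operators.

For self-adjoint $\Delta\in\mathcal H$, let $\nu_{\Delta,\fn}$ be the probability measure
which counts the eigenvalues of $\Delta$ on $\cA_\fn$ with their multiplicities. Define
$\nu_\Delta$ by
\[
\int f\,d\nu_\Delta=\vol(K')\int\tr\big(f(\Delta)\mid\pi^{K'}\big)\,d\mu_{Pl}(\pi).
\]

\begin{lemma}\label{lem:weak}
As $N\to\infty$, we have $\vol(K'K(\fn))\dim\cA_\fn\to\vol([G])$, and $\nu_{\Delta,\fn}$
converges weakly to $\nu_\Delta$.
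\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:main} to the powers $\Delta^j$ with $j\geq0$. The case $j=0$ is the
first claim. By the Plancherel formula, the other cases say that the moments converge. All
the measures are supported in the interval $[-\|\Delta\|_1,\|\Delta\|_1]$, so this implies
weak convergence.
\end{proof}

\subsection{The action of $\Gal(\C/\Q)$} \

The next proof uses the determinant argument of L\"uck \cite{Luc}, in the version for
algebraic coefficients from \cite{DLMSY}.

\begin{theorem}\label{thm:fdeg}
Let $S=\{w\}$ and let $\sigma$ be an irreducible smooth representation of $G(k_w)$. Put
$m_\fn(\sigma)=\dim\Hom_{G(k_w)}(\sigma,(L^2_\cusp)^{K(\fn)})$. Then
\[
\lim_{N\to\infty}\frac{\vol(K(\fn))}{\vol([G])}\,m_\fn(\sigma)=\mu_{Pl}(\{\sigma\}).
\]
\end{theorem}
\begin{proof}
Choose $K'$ and a nonzero vector in $\sigma^{K'}$. The algebra $\mathcal H$ is noetherian
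\cite{Ber}, so the annihilator of this vector is a left ideal with finitely many generators
$f_i$. Put $\Delta=\sum_if_i^*f_i$. For a unitary representation $\Pi$, the kernel of $\Delta$
on $\Pi^{K'}$ is $\Hom_{\mathcal H}(\sigma^{K'},\Pi^{K'})$. Therefore
\[
\nu_{\Delta,\fn}(\{0\})=m_\fn(\sigma)/\dim\cA_\fn,\qquad
\nu_\Delta(\{0\})=\vol(K')\,\mu_{Pl}(\{\sigma\}).
\]
By Lemma \ref{lem:weak} we must show that $\nu_{\Delta,\fn}(\{0\})\to\nu_\Delta(\{0\})$. Weak
convergence gives $\limsup\nu_{\Delta,\fn}(\{0\})\leq\nu_\Delta(\{0\})$. This suffices when
$\mu_{Pl}(\{\sigma\})=0$.

Otherwise $\sigma$ is square-integrable. Its central character has finite order, so by
\cite[Theorem 3.5]{KSV} it can be realized over $\overline\Q$. We can then choose the vector
and the $f_i$ such that the coefficients of $\Delta$ are integers of a number field $E$. Let
$B\geq1$ bound the $L^1$-norms of all Galois conjugates of $\Delta$, and put
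$D=\dim\cA_\fn$.

The product $\wp$ of the nonzero eigenvalues of $\Delta$ on $\cA_\fn$ is, up to sign, a
coefficient of its characteristic polynomial. Because of the lattice $\cA_\fn(\Z)$, it is a
nonzero integer of $E$, and each of its conjugates has absolute value at most $(2B)^D$.
Taking the norm to $\Q$ gives $|\wp|\geq(2B)^{-D[E:\Q]}$. If $j$ eigenvalues lie in
$(0,\epsilon)$ with $\epsilon<1$, then $|\wp|\leq\epsilon^jB^D$. Hence
\[
\nu_{\Delta,\fn}\big((0,\epsilon)\big)\leq([E:\Q]+1)\log(2B)/|\log\epsilon| .
\]
Weak convergence also gives $\liminf\nu_{\Delta,\fn}([0,\epsilon))\geq\nu_\Delta(\{0\})$.
Letting $\epsilon\to0$, we obtain $\liminf\nu_{\Delta,\fn}(\{0\})\geq\nu_\Delta(\{0\})$.
\end{proof}

Since the spaces $\cA_\fn$ are defined over $\Q$, the number $m_\fn(\sigma)$ does not change
when $\sigma$ is replaced by a Galois conjugate. So the argument of
\cite[Proposition 3.12]{KSV} applies directly to the groups $G(k_w)$ of positive
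characteristic.

The proof of the remaining part of Theorem \ref{thm:B} follows Serre \cite{Ser}.

\begin{theorem}\label{thm:field}
Suppose that $S$ contains a split place $v$ and that $K'=K_v\times K''$. For $B\geq1$, let
$\cA_\fn^{\leq B}\subset\cA_\fn$ be the sum of the contributions of the cuspidal
representations $\pi$ with $[\Q(\pi):\Q]\leq B$. Then
\[
\lim_{N\to\infty}\dim\cA_\fn^{\leq B}/\dim\cA_\fn=0 .
\]
\end{theorem}
\begin{proof}
Take $g\in G(k_v)\setminus K_v$, and let $\Delta$ be the sum of the double coset operators of
$g$ and $g^{-1}$. It is self-adjoint and its Satake transform is not constant. By Theorem
\ref{thm:sat}.(2), the measure $\nu_\Delta$ is the image of $\nu_v$ under this transform, so
it has no atoms.

As $\Delta$ preserves $\cA_\fn(\Z)$, its eigenvalues are algebraic integers, and all their
conjugates are bounded by $\|\Delta\|_1$. The eigenvalue of $\Delta$ on $\pi_v^{K_v}$ is fixed
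by every automorphism of $\C$ that fixes the class of $\pi$. Thus the eigenvalues on
$\cA_\fn^{\leq B}$ have degree at most $B$, and they lie in a finite set $Z$ independent of
$\fn$. By Lemma \ref{lem:weak} we have $\limsup\nu_{\Delta,\fn}(Z)\leq\nu_\Delta(Z)=0$.
\end{proof}

\end{document}
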